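\documentclass{amsproc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\M}{\mathcal{M}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\IR}{\mathbb{R}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\IS}{\mathbb{S}}
\newcommand{\Dsr}{\Delta_{\mathrm{sR}}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Maximally degenerate sub-Riemannian Laplacians]{Maximally degenerate sub-Riemannian Laplacians in dimension $3$}
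\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
On a closed contact sub-Riemannian manifold of dimension $3$, we study the Schr\"odinger operators whose spectrum is as degenerate as possible. We show that the standard sphere is determined, among all smooth contact sub-Riemannian $3$-manifolds, by the multiplicities of its eigenvalues alone. This solves the contact version of a problem of Yau. More generally, outside lens spaces, almost all eigenvalues below $\lambda$ of the sub-Riemannian Laplacian take $\cO(\lambda)$ values if and only if the metric is a Sasakian space form. When the total Webster curvature is nonpositive, an arbitrary potential is allowed, and it is then forced to be constant.
\end{abstract}

\maketitle

\section{Introduction}

Let $\M$ be a smooth, closed and connected manifold of dimension $3$, endowed with an oriented contact distribution $\xi$ and with a smooth metric $g$ on $\xi$. There is a unique contact form $\alpha$ with kernel $\xi$ such that $\alpha([X_1,X_2])=1$ for every positive orthonormal frame $(X_1,X_2)$ of $\xi$. We denote by $R$ its Reeb vector field, by $\varphi^t$ the Reeb flow and by $d\mu=|\alpha\wedge d\alpha|$ the Popp measure. We set $v:=\mu(\M)$ and $\la f\ra:=v^{-1}\int_\M fd\mu$. Let $\Dsr$ be the sub-Riemannian Laplacian associated with $g$ and $\mu$. Given $W\in\mathcal{C}^\infty(\M,\IR)$, this article is concerned with the multiplicities of the eigenvalues $\lambda_1\leq\lambda_2\leq\cdots$ of
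$$P:=-\Dsr+W.$$
They satisfy the Weyl law~\cite{CHT18}
\begin{equation}\label{e:weyl}
\#\{j:\lambda_j\leq\lambda\}\sim\frac{v}{32}\lambda^2.
\end{equation}

The metric has two basic local invariants, the Webster curvature $\kappa$ and the torsion $\tau$ (see \S\ref{ss:geometry}). We call it a \emph{Sasakian space form} if $\tau=0$ and $\kappa$ is constant. Examples are the Heisenberg nilmanifolds, the unit tangent bundles of surfaces of constant nonzero curvature with their horizontal distribution, and the \emph{standard sphere} $\IS^3=SU(2)$, which we normalize by $\kappa=1$. On the standard sphere, the distinct eigenvalues of $-\Dsr$ are the numbers $j/2$, $j\geq0$, and their multiplicities are
\begin{equation}\label{e:sigma}
\sigma(2j+1)=1,\ 4,\ 6,\ 8,\ 13,\ 12,\ 14,\ 24,\ \ldots,
\end{equation}
where $\sigma(n)$ is the sum of the divisors of $n$.

On a Sasakian space form, the Reeb flow is periodic and most eigenvalues have a multiplicity of the order of $\lambda$. This degeneracy is what allows eigenfunctions to concentrate on any given Reeb orbit~\cite[\S3]{CHT18}. On unit tangent bundles, and in a semiclassical scaling, Rivi\`ere proved that a potential obstructs such a concentration through its average along the Reeb flow~\cite{Riv23}; see also~\cite{AR23}. One may then ask whether \emph{any} choice of potential or of metric, other than the obvious ones, keeps the spectrum degenerate. To make this precise, we say that $P$ is \emph{maximally degenerate} if there exists $\Lambda\subset\IR$ such that
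\begin{equation}\label{e:MD}
\delta(\Lambda):=\liminf_{\lambda\to\infty}\frac{\#(\Lambda\cap[0,\lambda])}{\lambda}<\infty,\qquad\#\{j:\lambda_j\leq\lambda,\ \lambda_j\notin\Lambda\}=o(\lambda^2).
\end{equation}
We shall see that $\delta(\Lambda)=0$ never occurs, which explains the terminology. Property~\eqref{e:MD} holds for instance if the gaps between distinct eigenvalues are bounded from below.

\subsection{Main results}

Our first result is that one can recognize the standard sphere without knowing any of its eigenvalues.

\begin{theorem}\label{t:sphere}
Suppose that the distinct eigenvalues of $-\Dsr$, listed in increasing order, have the multiplicities~\eqref{e:sigma}. Then, up to multiplying $g$ by a constant, $(\M,\xi,g)$ is isometric to the standard sphere.
\end{theorem}

Nothing is assumed here on the topology of $\M$, on the contact structure or on the Reeb flow. The metric is neither supposed to be analytic nor close to the standard one. This Theorem is deduced from the following classification, in which $\IS^3$ is counted among the lens spaces.

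\begin{theorem}\label{t:main}
Suppose that we are in one of the following situations:
\begin{enumerate}
\item $W=0$ and $\M$ is not a lens space;
\item $W$ is arbitrary and $\la\kappa\ra\leq0$;
\item $W=\kappa/4$, i.e. $P$ is the CR Yamabe operator.
\end{enumerate}
Then, the following are equivalent:
\begin{enumerate}
\item[(a)] $P$ is maximally degenerate;
\item[(b)] $(\M,\xi,g)$ is a Sasakian space form and $W$ is constant;
\item[(c)] property~\eqref{e:MD} holds with $\Lambda$ an arithmetic progression.
\end{enumerate}
If $W=0$ and $\M$ is a lens space, then \emph{(b)} still follows from~\eqref{e:MD} provided that $8\pi^2\delta(\Lambda)^2\leq3v$.
\end{theorem}

On the standard sphere, one has $8\pi^2\delta(\Lambda)^2=2v$ for $\Lambda$ the spectrum. Replacing $\mu$ by another smooth measure amounts to adding a potential~\cite[\S2.1]{CHT18}, so that case (2) covers the sub-Riemannian Laplacians associated with all smooth measures. For the geometries of~\cite{Riv23}, we obtain the following statement. It concerns the size of perturbation that is critical in that reference ($\delta_h=h$), and it applies even if the averages of $W$ along the fibers vanish.

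\begin{coro}\label{c:potential}
Let $\M$ be the unit tangent bundle of a closed oriented surface of constant curvature $\pm1$, with its horizontal distribution. If $W$ is not constant, then $-\Dsr+W$ is not maximally degenerate. In particular, it has distinct eigenvalues that are arbitrarily close to each other.
\end{coro}

\begin{remark}
We do not know if the bound on $\delta(\Lambda)$ is needed on lens spaces. Our proof uses it only when the space of Reeb orbits is a bad orbifold. We do not treat general potentials on general metrics with $\la\kappa\ra>0$ either.
\end{remark}

\subsection{Relation with Zoll manifolds}

Yau asked whether a Riemannian metric on $\IS^2$ with multiplicities $1,3,5,\ldots$ has to be round~\cite{Yau93}. This is true for surfaces of revolution~\cite{Eng92,Zel96}. In~\cite{Zel96}, from which we borrow the expression ``maximally degenerate'', Zelditch showed that such a metric is Zoll and that all its band invariants vanish; see also~\cite{Zel14}. To the best of our knowledge, the Riemannian problem is open in general, and we do not address it here. Related results on Zoll manifolds concern the splitting of eigenvalues by a potential~\cite{Wei77,Gui78} and the relation between spectral gaps, periodicity and quantum limits~\cite{Hel77,MR16,HPT18}.

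The first part of our proof follows this Riemannian pattern. It relies on the known decomposition of $P$ into Landau levels, indexed by an odd integer $\ell$, each of which is a Toeplitz operator quantizing the Reeb flow~\cite{BdMG81,CHT18,CdV24,Ben25}. In the spirit of~\cite{Hel77}, we show that~\eqref{e:MD} makes the Reeb flow periodic. Weinstein's averaging method~\cite{Wei77} then shows that the first three band invariants of each level are constant.

The second part has no counterpart on Zoll surfaces. Level $\ell$ occupies a set of density proportional to $1/\ell$. As $\sum1/\ell$ diverges, different levels must share their eigenvalues, and this gives five scalar equations. Taken separately, they are of little use: two of them are not local, and the other three contain cubic terms without sign. The main point of the article is that these defects cancel in suitable linear combinations, leaving the two identities of Proposition~\ref{p:identities}. One of them involves a positive definite quadratic form, and the other one is handled with the hyperbolic isoperimetric inequality.

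\subsection{Organization of the article}
Section~\ref{s:prelim} fixes the conventions and introduces the Landau levels. In Section~\ref{s:normalform}, we prove that the Reeb flow of a maximally degenerate operator is periodic, and we put its levels in normal form. The two integral identities are derived in Section~\ref{s:identities}, and they are used in Section~\ref{s:endproof} to prove the main results. Appendix~\ref{a:toric} computes the universal constants of Section~\ref{s:identities} on a family of examples. Appendix~\ref{a:pdo} lists the facts on the Heisenberg calculus that we use.

\section{Geometric and microlocal preliminaries}\label{s:prelim}

We write $D:=-iR$. The letters $k\geq0$ and $\ell$ are always related by $\ell=2k+1$.

\subsection{Curvature and torsion}\label{ss:geometry}

Let $(\eta^1,\eta^2,\alpha)$ be the coframe dual to $(X_1,X_2,R)$ and set $\eta=\eta^1+i\eta^2$. There exist a unique real $1$-form $\omega$ (the Tanaka--Webster connection) and a unique complex function $\tau$ such that
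\begin{equation}\label{e:structure}
d\alpha=-\eta^1\wedge\eta^2,\qquad d\eta=-i\omega\wedge\eta+\tfrac{i}{2}\tau\,\alpha\wedge\overline{\eta}.
\end{equation}
We set $\kappa:=-d\omega(X_1,X_2)$. A quantity $f$ has \emph{spin} $j$ if it is multiplied by $e^{ij\phi}$ when $\eta$ is replaced by $e^{i\phi}\eta$. Thus $\kappa$ has spin $0$ and $\tau$ has spin $2$. We write $df+ijf\omega=(\nabla_1f)\eta^1+(\nabla_2f)\eta^2+(\nabla_0f)\alpha$. The operators $\nabla_\pm:=\nabla_1\pm i\nabla_2$ shift the spin by $\pm1$ and, on spin $j$,
\begin{equation}\label{e:commutator}
\nabla_+\nabla_--\nabla_-\nabla_+=2(-i\nabla_0-j\kappa).
\end{equation}
On functions, $\Dsr=\frac12(\nabla_+\nabla_-+\nabla_-\nabla_+)$. The torsion vanishes if and only if $\varphi^t$ preserves $g$, and $\kappa$ is then the Gauss curvature of the local quotients by the flow.

Suppose that $\varphi^t$ is periodic, with minimal common period $T$. The quotient $\Sigma$ is a closed oriented $2$-orbifold of area $v/T$, and all the orbits but finitely many have minimal period $T$. The number $v/T^2$ is the absolute value of the Euler number of the fibration. It is rational, and it is an integer if the circle action is free. Averaging $g$ along the flow and normalizing the area form, we get an invariant metric $g_0$ with the same contact form $\alpha$. By the Gauss--Bonnet formula, the mean value of its Webster curvature is
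\begin{equation}\label{e:kappa0}
\kappa_0:=\frac{2\pi T\chi(\Sigma)}{v},
\end{equation}
where $\chi(\Sigma)\leq2$ is the orbifold Euler characteristic.

\subsection{Sasakian space forms}\label{ss:spaceform}

The standard sphere has $v=16\pi^2$ and $T=4\pi$. By the Peter--Weyl Theorem, $L^2(\IS^3)$ is the sum, over $\ell$ and over $\rho\in\frac12\IZ$, of spaces of dimension $2|\rho|+\ell$ on which
\begin{equation}\label{e:sphere}
D=\rho,\qquad-\Dsr=\ell|\rho|+\frac{\ell^2-1}{4}=\frac{\ell(\ell+4|\rho|)-1}{4}.
\end{equation}
This gives~\eqref{e:sigma}. The other space forms are described by the following classical Lemma.

\begin{lemma}\label{l:spaceform}
On a Sasakian space form, the Reeb flow is periodic. For each $\ell$ and each large enough $\rho\in\frac{2\pi}{T}\IZ$, the number $\ell\rho+\frac{\ell^2-1}{4}\kappa$ is an eigenvalue of $-\Dsr$ on a subspace of $\ker(D-\rho)$ of dimension $\frac{v\rho}{2\pi T}+\cO_\ell(1)$. Moreover,
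\begin{equation}\label{e:heat}
\tr e^{t\Dsr}=\frac{v}{16t^2}e^{\kappa t/4}+\cO(t^\infty),\qquad t\to0^+.
\end{equation}
\end{lemma}

\begin{proof}
The universal cover is $SU(2)$, the Heisenberg group or $\widetilde{SL}_2(\IR)$, and the Reeb orbits of a compact quotient form a Seifert fibration~\cite[\S4]{Sco83}. Consider quantities of spin between $-k-1$ and $0$ on which $-i\nabla_0=\rho$. For large $\rho$, the operator $\nabla_+$ is injective on them by~\eqref{e:commutator}. By the Riemann--Roch formula on $\Sigma$~\cite{Kaw79}, the kernel of $\nabla_-$ on spin $-k$ then has dimension $\frac{v\rho}{2\pi T}+\cO_\ell(1)$. By~\eqref{e:commutator} again, its image under $\nabla_+^k$ consists of eigenfunctions with eigenvalue $\ell\rho+k(k+1)\kappa$.

By~\cite{BGS84}, $\tr e^{t\Dsr}\sim v\sum_{j\geq0}c_j\kappa^jt^{j-2}$ with universal constants $c_j$. Hence it suffices to check~\eqref{e:heat} on the standard sphere. The Mellin transform of $\sum_{n\text{ odd}}\sigma(n)e^{-tn/4}$ is $4^s\Gamma(s)\zeta_o(s)\zeta_o(s-1)$, where $\zeta_o(s)=(1-2^{-s})\zeta(s)$ vanishes at $0,-2,-4,\ldots$ Its only pole is $s=2$, with residue $\pi^2$, and~\eqref{e:heat} follows.
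\end{proof}

Together with their complex conjugates, the eigenfunctions of level $\ell$ account for $(1+o(1))\frac{v\lambda^2}{4\pi^2\ell^2}$ eigenvalues below $\lambda$. Since $\sum\ell^{-2}=\pi^2/8$, these levels exhaust~\eqref{e:weyl}.

\subsection{Landau levels}\label{ss:landau}

We return to an arbitrary pair $(g,W)$ and we fix $\ell$. As recalled in Appendix~\ref{a:pdo}, there is an orthogonal projector $\Pi$, unique modulo smoothing operators, which commutes with $P$ modulo smoothing operators and whose principal symbol is the projector on the $k$-th Hermite function. It comes with a filtered algebra $(\cT^j)_{j\in\IZ}$ of \emph{Toeplitz operators} acting on $\Ran\Pi$. An element of $\cT^j$ has a symbol in $\mathcal{C}^\infty(\M)$, which vanishes if and only if the operator lies in $\cT^{j-1}$. Symbols are multiplicative, so that $[\cT^i,\cT^j]\subset\cT^{i+j-1}$. The operator $\Pi a\Pi\in\cT^0$ has symbol $a$, while $\Pi D\Pi\in\cT^1$ has symbol $1$ and
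$$L:=\Pi P\Pi\in\cT^1$$
has symbol $\ell$. Finally, there is a trace $\res$ on this algebra, which vanishes on $\cT^{-3}$ and is equal on $\cT^{-2}$ to the integral of the symbol against $\mu$.

The difference between $P$ and $L\oplus(1-\Pi)P(1-\Pi)$ is smoothing. It is thus bounded, in the sense of forms, by $C_N(P+C)^{-N}$ for every $N$. By the min-max principle, \emph{the eigenvalues of $L$ coincide up to $\cO(\lambda^{-\infty})$ with a subsequence of $(\lambda_j)_{j\geq1}$}, multiplicities being taken into account.

We also need the following version of the trace formula of~\cite{BdMG81}.

\begin{lemma}\label{l:trace}
Let $A\in\cT^1$ be selfadjoint with symbol $1$. Let $S>0$ and let $a\in\mathcal{C}^\infty(\M)$ be supported in the open set $\M_S:=\{x:\varphi^t(x)\neq x\text{ for }0<|t|\leq S\}$. If $\widehat{\psi}\in\mathcal{C}^\infty_c((-S,S))$, then
$$\tr\big(a\,\psi(A-\lambda)\Pi\big)=\frac{\lambda}{4\pi^2}\int_\IR\psi\int_\M a\,d\mu+o(\lambda),\qquad\lambda\to+\infty.$$
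\end{lemma}

\begin{proof}
We use the notation of Appendix~\ref{a:pdo}. Since $[D,\Pi]\in\cI^0$, one has $A+(1-\Pi)D(1-\Pi)=D+K$ with $K\in\cI^0$. Property (H3), applied to $e^{-itD}e^{it(D+K)}$, gives $e^{itA}\Pi=(\varphi^t)^*C_t$, where $C_t$ is a smooth family in $\cI^0$ and $C_0=\Pi$. The kernel of $C_t$ is smooth away from the diagonal. Hence, the only singularity of $\tr(ae^{itA}\Pi)$ in $(-S,S)$ is $t=0$. In Darboux coordinates, $\varphi^t$ is a translation. For small $t$, the kernel of $C_t$ at $(\varphi^t(x),x)$ thus equals $\int_0^\infty e^{it\rho}c(t,x,\rho)d\rho$, where $c$ is a symbol of order $1$ in $\rho$. As the principal symbol of $\Pi$ has rank one, $c(0,x,\rho)\sim\rho/4\pi^2$. We conclude by Fourier inversion.
\end{proof}

For small $S$, one has $\M_S=\M$. It follows that $A$ has $\cO(\lambda)$ eigenvalues in $[\lambda,\lambda+1]$ and that, for every smooth $a$,
\begin{equation}\label{e:localweyl}
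\tr\big(a\mathbf{1}_{A\leq\lambda}\Pi\big)=\frac{\lambda^2}{8\pi^2}\int_\M a\,d\mu+o(\lambda^2).
\end{equation}

\section{Normal form procedure}\label{s:normalform}

In this section, we suppose that~\eqref{e:MD} holds.

\subsection{Periodicity of the Reeb flow}

\begin{lemma}\label{l:periodic}
The Reeb flow is periodic.
\end{lemma}

\begin{proof}
Take $\ell=1$. Suppose that $\M_S\neq\emptyset$ and pick a nonzero $a\geq0$ supported in $\M_S$. Choose $\psi\geq0$ as in Lemma~\ref{l:trace}, with $\psi\geq1$ on $[-1/S,1/S]$ and $\int\psi\leq C/S$, where $C$ is an absolute constant. All the eigenvalues of $L$ below $\lambda$, except $o(\lambda^2)$ of them, are within $1/S$ of $\Lambda$. Therefore
$$\tr(a\mathbf{1}_{L\leq\lambda}\Pi)\leq\sum_{\lambda'\in\Lambda\cap[0,\lambda+1/S]}\tr(a\psi(L-\lambda')\Pi)+o(\lambda^2).$$
Lemma~\ref{l:trace} and~\eqref{e:localweyl} give $S\leq2C\delta(\Lambda)$. Hence all the orbits are closed. By Wadsley's Theorem~\cite{Wad75}, a Reeb flow with this property has a common period.
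\end{proof}

\subsection{Averaging}\label{ss:averaging}

Let $g_0$ be the invariant metric of \S\ref{ss:geometry} and let $\eta_0$ be a coframe for it. There is a unique $w$ of spin $2$ such that
\begin{equation}\label{e:beltrami}
\eta=\sqrt{1+|w|^2}\,\eta_0+w\overline{\eta}_0
\end{equation}
is a coframe for $g$. We join $(g_0,0)$ to $(g,0)$ by multiplying $w$ by a parameter, and then $(g,0)$ to $(g,W)$ by multiplying $W$ by a parameter. This gives a piecewise smooth path of operators $(P_s)_{0\leq s\leq1}$ with $P_1=P$, along which $\alpha$, $R$ and $\mu$ are fixed.

Fix $\ell$ and let $\Pi_s$ be the corresponding projectors. By averaging, we can choose $\Pi_0$ commuting exactly with $D$. After removing a finite dimensional space, we can also suppose that $D>0$ on $\Ran\Pi_0$. In the rest of this section, $\cT^j$ refers to $\Pi_0$.

\begin{lemma}\label{l:normalform}
There exist piecewise smooth families of unitary operators $\mathcal{U}_s\in\operatorname{Id}+\cI^0$ and of selfadjoint operators $Q_s\in\cT^0$ such that $\mathcal{U}_0=\operatorname{Id}$, $\Pi_s=\mathcal{U}_s\Pi_0\mathcal{U}_s^{-1}$ and
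$$\mathcal{U}_s^{-1}\Pi_sP_s\Pi_s\mathcal{U}_s=\ell D+Q_s\mod\cT^{-3},\qquad[D,Q_s]=0.$$
\end{lemma}

\begin{proof}
The solution to $\dot{\mathcal{U}}_s=[\dot\Pi_s,\Pi_s]\mathcal{U}_s$ conjugates $\Pi_0$ to $\Pi_s$. This reduces us to an operator $\ell D+V$ with $V\in\cT^0$. Suppose more generally that we have reached $\ell D+Q+V$, where $Q\in\cT^0$ commutes with $D$ and $V\in\cT^{-j}$. Let $\overline{V}$ be the average of $e^{itD}Ve^{-itD}$ over $[0,T]$. Integrating along the circle action, we find a selfadjoint $F\in\cT^{-j}$, depending linearly on $V-\overline{V}$, such that $i\ell[F,D]=\overline{V}-V$. Then
$$e^{iF}(\ell D+Q+V)e^{-iF}=\ell D+Q+\overline{V}\mod\cT^{-j-1}.$$
We apply this for $j=0,1,2$. At $s=0$, all the operators $F$ vanish.
\end{proof}

Set $\mathcal{H}_\rho:=\Ran\Pi_0\cap\ker(D-\rho)$ for $\rho\in\frac{2\pi}{T}\IZ$. If $A\in\cT^0$ commutes with $D$ and has symbol $a$, then
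\begin{equation}\label{e:szego}
\tr\big(A|_{\mathcal{H}_\rho}\big)=\frac{\rho}{2\pi T}\int_\M a\,d\mu+o(\rho).
\end{equation}
Indeed, up to $\cO(1)$, the left-hand side is $\tr(a\mathbf{1}_{D=\rho}\Pi_0)$. We split $a$ into two parts. For the part supported away from the exceptional orbits, we use Lemma~\ref{l:trace} with $S=3T/4$ and with the $T$-translates of $\widehat\psi$ summing to $2\pi/T$, so that $\psi(D-\rho)=\mathbf{1}_{D=\rho}$. The other part is dominated by a function $a'\geq0$ with arbitrarily small integral. By the same Lemma with $S$ small, it contributes at most $C\rho\int a'd\mu+o(\rho)$.

\begin{lemma}\label{l:scalar}
There exist real numbers $a_\ell$, $b_\ell$ and $c_\ell$ such that
$$Q_1=a_\ell+b_\ell D^{-1}+c_\ell D^{-2}\mod\cT^{-3}.$$
\end{lemma}

\begin{proof}
By the min-max principle, the eigenvalues of $\ell D+Q_1$ and of $L$ agree up to $\cO(\lambda^{-3})$. Thanks to~\eqref{e:MD} and~\eqref{e:szego}, there is thus a set of $\rho$ of density one along which the following holds: the proportion of the eigenvalues of $\ell D+Q_1$ on $\mathcal{H}_\rho$ that are within $\cO(\rho^{-3})$ of $\Lambda$ tends to $1$. These eigenvalues lie at a bounded distance from $\ell\rho$. As $\delta(\Lambda)<\infty$, there is an integer $N$ such that the relevant interval contains at most $N$ points of $\Lambda$ for a set of $\rho$ of positive upper density. We fix a sequence $\rho\to\infty$ that belongs to both sets.

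Let $0\leq j\leq2$ and suppose that $Q_1$ is the sum of a polynomial in $D^{-1}$ and of $D^{-j}A$, where $A\in\cT^0$ has symbol $a$. Applying~\eqref{e:szego} to the powers of $A$, we see that the distribution of the eigenvalues of $A|_{\mathcal{H}_\rho}$ converges to $a_*\mu/v$. Along our sequence, almost all these eigenvalues are within $\cO(\rho^{j-3})$ of at most $N$ points. Hence $a_*\mu$ has finite support. As $\M$ is connected, $a$ is constant. The Lemma follows by induction on $j$.
\end{proof}

\subsection{Resonances between the levels}

Set $\beta_\ell:=\ell b_\ell$ and $\gamma_\ell:=\ell^2c_\ell+a_\ell\beta_\ell$. The proof above shows that, for a set of density one of values of $n$ in the progression $a_\ell+\frac{2\pi\ell}{T}\IZ$, the set $\Lambda$ contains a point of the form
\begin{equation}\label{e:points}
n+\frac{\beta_\ell}{n}+\frac{\gamma_\ell}{n^2}+\cO_\ell(n^{-3}).
\end{equation}

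\begin{lemma}\label{l:resonance}
One has $T\leq2\pi\delta(\Lambda)$. If $\beta_\ell$ and $\gamma_\ell$ are polynomials in $\ell$, then they are constant.
\end{lemma}

\begin{proof}
The differences between elements of two such progressions form a discrete set. If a large point of $\Lambda$ is of the form~\eqref{e:points} for two levels, the two values of $n$ are thus equal, and so are the two pairs $(\beta_\ell,\gamma_\ell)$. Hence, if these pairs are distinct on a finite set $\mathcal{L}$ of levels, then
$$\sum_{\ell\in\mathcal{L}}\frac{T}{2\pi\ell}\leq\delta(\Lambda).$$
The first claim is the case $\mathcal{L}=\{1\}$. The second one holds because a nonconstant polynomial is injective near $+\infty$, while $\sum1/\ell$ diverges.
\end{proof}

\section{Two integral identities}\label{s:identities}

Introduce the function $U:=W-\kappa/4$ and the quantities of spin $1$
$$X:=-2\nabla_+\kappa,\qquad Y:=-\nabla_-\tau,\qquad Z:=\nabla_+W.$$
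We write $X\cdot Y=\re(X\overline{Y})$, and we denote by $\Var$ and $\Cov$ the variance and covariance with respect to $\mu/v$. The quadratic form
$$\mathcal{Q}:=5|X|^2+5X\cdot Y+3|Y|^2+52Z\cdot X+16Z\cdot Y+150|Z|^2$$
is \emph{positive definite}, as the leading principal minors of its matrix are $5$, $35/4$ and $9/2$. The rigidity statements all come from the next result.

\begin{prop}\label{p:identities}
If $P$ is maximally degenerate, then
\begin{equation}\label{e:first}
3\Var(\kappa)+6\la|\tau|^2\ra-24\Cov(W,\kappa)=4\big(\la\kappa\ra^2-\kappa_0^2\big)
\end{equation}
and
\begin{equation}\label{e:second}
\la\mathcal{Q}\ra=75\la\kappa\ra\Var(U).
\end{equation}
If moreover $X=Y=Z=0$, then $\la\kappa|\tau|^2\ra=0$.
\end{prop}

\subsection{Residues of the Landau levels}

We first compute some residues. No degeneracy is assumed in this paragraph, and $P^{-1}$ stands for a parametrix. We set $J:=-\re(i\overline{\tau}\nabla_0\tau)$ and, for $Q\in\cT^0$ commuting with $D$,
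$$z(Q):=\frac1\ell\res(QD^{-1})-\frac{1}{2\ell^2}\res(Q^2D^{-2}).$$

\begin{lemma}\label{l:residues}
For every $\ell$, the following hold.
\begin{enumerate}
\item For $f\in\mathcal{C}^\infty(\M)$, $\res(f\Pi P^{-1})=\int_\M f\big(\frac{\kappa}{4}-\frac{U}{\ell^2}\big)d\mu$.
\item If the Reeb flow is periodic and $\tau=W=0$, then $\res\Pi=\res(\Pi D)=0$,
$$\res(\Pi D^{-1})=\frac{\ell}{2}\int_\M\kappa\,d\mu,\qquad z(L-\ell D)=\frac{3\ell^2-2-\ell^{-2}}{32}\int_\M\kappa^2d\mu.$$
\item Along a path of metrics with fixed $\alpha$ and with $W=0$, one has
$$\res(\Pi\dot PP^{-1})=\ell^2G_2+G_0+\ell^{-2}G_{-2},$$
where the $G_j$ do not depend on $\ell$ and
$$G_{-2}=-\frac{1}{32}\frac{d}{ds}\int_\M\kappa^2d\mu,\qquad\frac{G_2}{3}+G_0=-\frac1{32}\frac{d}{ds}\int_\M(\kappa^2+2|\tau|^2)d\mu.$$
\item One has $\res(\Pi P)=v(\ell^4r_4+\ell^2r_2+r_0)$, where $1536\,r_j$ is the mean value of the linear combination given by the following table.
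\end{enumerate}
$$\renewcommand{\arraystretch}{1.3}
\begin{array}{c|cccccccc}
&|X|^2&X\cdot Y&|Y|^2&2\kappa|\tau|^2&J&Z\cdot X&Z\cdot Y&|Z|^2\\\hline
r_4&-10&-\frac{85}{2}&-\frac{130}{3}&-\frac56&-\frac{20}{3}&0&0&0\\
r_2&12&-9&-40&11&-62&192&336&0\\
r_0&-2&\frac{23}{2}&6&\frac92&-18&-64&80&-384
\end{array}$$
\end{lemma}

The vanishing of $\res\Pi$ is an instance of a general phenomenon~\cite{BdM06}.

\begin{proof}
Give weight $1$ to $\nabla_\pm$ and weight $2$ to $i\nabla_0$, $\kappa$, $\tau$ and $W$. By property (H5) of Appendix~\ref{a:pdo}, the residue density of each of these operators is a universal polynomial in these quantities. It has real coefficients and spin $0$, and it has weight $4+2j$ for an operator in $\cT^j$. The coefficients depend only on $\ell$, and we determine them on examples.

On the standard sphere, (H4) and~\eqref{e:sphere} show that $\res(\Pi f(D))/v$ is the coefficient of $\rho^{-1}$ in the expansion of $(\rho+\ell/2)f(\rho)$ at infinity. The density in (1) is a combination of $\kappa$ and $W$. The standard sphere with a constant potential thus gives (1).

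When $\tau=W=0$, the only integral invariants of weights $2$ and $4$ are $\int\kappa$ and $\int\kappa^2$. The standard sphere then gives all the formulas in (2), except the one for $\res(\Pi D)$. The latter is of the form $c\int\kappa^3+c'\int|X|^2$, and the standard sphere gives $c=0$. Along a path of invariant metrics with fixed $\alpha$, the projectors are conjugate by operators commuting with $D$. Thus $\res(\Pi D)$ is constant along such paths, and $c'=0$.

In (3), choose the coframes so that $\dot\eta=\varepsilon\overline\eta$, where $\varepsilon$ has spin $2$ and weight $0$. After integrating by parts, the residue takes the form $\int\re(\overline\varepsilon G)d\mu$, where $G$ has spin $2$ and weight $4$. By~\eqref{e:commutator}, $G$ is a real combination of
\begin{equation}\label{e:list4}
\nabla_+^2\kappa,\qquad\nabla_+\nabla_-\tau,\qquad\kappa\tau,\qquad i\nabla_0\tau.
\end{equation}
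The derivatives of $\int\kappa^2$ and $\int|\tau|^2$ have the same form.

In (4), the linear terms are divergences and the residue is real. After integrating by parts and using~\eqref{e:commutator} to eliminate $|\nabla_+\tau|^2$, we are left with the eight quantities of the table and with
\begin{equation}\label{e:list6}
\kappa^3,\qquad W^3,\qquad\kappa W^2,\qquad\kappa^2W,\qquad|\tau|^2W.
\end{equation}
In Appendix~\ref{a:toric}, we show that the metrics invariant under a $2$-torus determine all the coefficients in (3) and (4), and we compute them.
\end{proof}

\subsection{Proof of Proposition~\ref{p:identities}}

We use the path of \S\ref{ss:averaging}. Since $\res$ is a trace that vanishes on $\cT^{-3}$,
$$\frac{d}{ds}z(Q_s)=\res\big(\dot Q_s(\ell D+Q_s)^{-1}\big).$$
By Lemma~\ref{l:normalform}, $\dot Q_s$ equals $\Pi_0\mathcal{U}_s^{-1}\dot P_s\mathcal{U}_s\Pi_0$, modulo $\cT^{-3}$ and modulo a commutator with $\ell D+Q_s$. This commutator does not contribute, so that
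$$\frac{d}{ds}z(Q_s)=\res(\Pi_s\dot P_sP_s^{-1}).$$
We integrate this relation using Lemma~\ref{l:residues}. Item (2) gives the initial value, item (3) deals with the first part of the path and item (1) with the second one. We get $z(Q_1)=v(\ell^2z_2+z_0+\ell^{-2}z_{-2})$, with
\begin{equation}\label{e:z}
z_{-2}=-\frac12\la U^2\ra,\qquad\frac{z_2}{3}+z_0=-\frac{1}{32}\la\kappa^2+2|\tau|^2\ra+\frac14\la W\kappa\ra.
\end{equation}

On the other hand, Lemma~\ref{l:scalar} and item (2) of Lemma~\ref{l:residues} yield
$$\frac{\res(\Pi P^{-1})}{v}=\frac{\kappa_0}{2}-\frac{a_\ell}{\ell^2},\qquad\frac{z(Q_1)}{v}=\frac{a_\ell\kappa_0}{2}+\frac{b_\ell}{\ell}-\frac{a_\ell^2}{2\ell^2},\qquad\frac{\res(\Pi P)}{v}=\frac{\ell b_\ell\kappa_0}{2}+c_\ell.$$
By item (1), the first equality reads $\ell^2\kappa_0/2-a_\ell=\ell^2\la\kappa\ra/4-\la U\ra$. The other two then become
\begin{align*}
\beta_\ell&=\ell^4z_2+\ell^2z_0+z_{-2}-\frac{\ell^4\kappa_0^2}{8}+\frac12\Big(\frac{\ell^2\la\kappa\ra}{4}-\la U\ra\Big)^2,\\
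\gamma_\ell&=\ell^6r_4+\ell^4r_2+\ell^2r_0-\beta_\ell\Big(\frac{\ell^2\la\kappa\ra}{4}-\la U\ra\Big).
\end{align*}
These are polynomials in $\ell$, and they are constant by Lemma~\ref{l:resonance}.

In $\beta_\ell$, we add one third of the coefficient of $\ell^4$ to the coefficient of $\ell^2$. This gives
$$\frac{z_2}{3}+z_0-\frac{\kappa_0^2}{24}+\frac{\la\kappa\ra^2}{96}-\frac{\la\kappa\ra\la U\ra}{4}=0,$$
which is~\eqref{e:first} thanks to~\eqref{e:z}. The constant term shows that $\beta_\ell=-\frac12\Var(U)$. Hence, the fact that $\gamma_\ell$ is constant means that
$$r_4=r_2=0,\qquad r_0=-\frac18\la\kappa\ra\Var(U).$$
Now the table gives
$$81r_4-45r_2+125r_0=-\frac{5}{24}\la\mathcal{Q}\ra,$$
the two columns $2\kappa|\tau|^2$ and $J$ cancelling out. This proves~\eqref{e:second}. Finally, if $X=Y=Z=0$, then $r_4=r_2=0$ is a linear system for $\la2\kappa|\tau|^2\ra$ and $\la J\ra$. The corresponding minor of the table equals $125$, so that both quantities vanish.\qed

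\section{Proof of the main Theorems}\label{s:endproof}

\subsection{An isoperimetric inequality}

The right-hand side of~\eqref{e:first} is controlled by the following Lemma.

\begin{lemma}\label{l:isoperimetric}
Suppose that the Reeb flow is periodic and set $\varpi:=\la\kappa\ra-\kappa_0$. Then
$$\la|\tau|^2\ra\geq4\varpi^2+\frac{8\pi}{T}|\varpi|.$$
\end{lemma}

\begin{proof}
With the coframes related by~\eqref{e:beltrami}, the difference $\omega-\omega_0$ is a global $1$-form. Since $\alpha\wedge d\omega=\kappa\,\alpha\wedge d\alpha$, Stokes' formula gives $\varpi=\la(\omega-\omega_0)(R)\ra$.

Along an orbit of minimal period $T$, take $\eta_0$ invariant by the flow, so that $\omega_0(R)=0$. Write $w=e^{i\phi}\sinh(r/2)$ and view $(r,\phi)$ as polar coordinates on the hyperbolic plane. By~\eqref{e:structure}, the Lie derivative of $\eta$ along $R$ is $-i\omega(R)\eta+\frac i2\tau\overline\eta$. Differentiating~\eqref{e:beltrami} along the orbit, we find
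$$\omega(R)=\tfrac12(\cosh r-1)\dot\phi,\qquad|\tau|^2=\dot r^2+\dot\phi^2\sinh^2r.$$
Thus $w$ describes a closed curve of length $\mathsf{L}=\int_0^T|\tau|dt$ and of algebraic area $\mathsf{A}=2\int_0^T\omega(R)dt$. Every closed curve in the hyperbolic plane, simple or not, satisfies $\mathsf{L}^2\geq4\pi|\mathsf{A}|+\mathsf{A}^2$~\cite{Teu91}. We conclude by using $\mathsf{L}^2\leq T\int_0^T|\tau|^2dt$, integrating over the orbits and applying Jensen's inequality.
\end{proof}

\subsection{Proof of Theorem~\ref{t:main} and of Corollary~\ref{c:potential}}

It is clear that (c) implies (a). If (b) holds, then $\kappa T\in2\pi\mathbb{Q}$ by~\eqref{e:kappa0}. The eigenvalues of Lemma~\ref{l:spaceform} thus lie in a single arithmetic progression, and (c) follows.

Suppose now that (a) holds. In cases (2) and (3), the right-hand side of~\eqref{e:second} is nonpositive. Hence $X=Y=Z=0$ and, as $\xi$ is bracket generating, $\kappa$ and $W$ are constant. If $\kappa\neq0$, then $\tau=0$ by the last part of Proposition~\ref{p:identities}. If $\kappa=0$, then~\eqref{e:first} reads $6\la|\tau|^2\ra=-4\kappa_0^2$, and again $\tau=0$.

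It remains to treat the case where $W=0$ and $\la\kappa\ra>0$. Combining~\eqref{e:first} with Lemma~\ref{l:isoperimetric}, we get
$$3\Var(\kappa)+20\varpi^2+\frac{48\pi}{T}|\varpi|\leq8\kappa_0\varpi.$$
This excludes $\kappa_0\leq0$, for then $\varpi>0$. If $0<\kappa_0T\leq6\pi$, it forces $\varpi=0$, and~\eqref{e:first} gives (b). We are thus left with checking that $\kappa_0T\leq6\pi$, knowing that $\chi(\Sigma)>0$.

If $\M$ is not a lens space, then $\Sigma$ is a good orbifold, and it is thus finitely covered by $\IS^2$~\cite[\S\S2--3]{Sco83}. The corresponding cover of $\M$ carries a free circle action, with the same $T$ and $\kappa_0$ and with a volume $v'\geq T^2$. By~\eqref{e:kappa0}, $\kappa_0T=4\pi T^2/v'\leq4\pi$. If instead $8\pi^2\delta(\Lambda)^2\leq3v$, then Lemma~\ref{l:resonance} gives $T^2\leq3v/2$, so that $\kappa_0T\leq4\pi T^2/v\leq6\pi$. This ends the proof of Theorem~\ref{t:main}.

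In Corollary~\ref{c:potential}, one has $\tau=0$ and $\kappa=\pm1$. Curvature $-1$ falls into case (2). In curvature $1$, identity~\eqref{e:second} reads $\la|Z|^2\ra=\frac12\Var(W)$. Here $\M=SO(3)$, on which the first nonzero eigenvalue of $-\Dsr$ equals $1$. Hence $W$ is constant.

\subsection{Proof of Theorem~\ref{t:sphere}}

Rescale $g$ so that $v=16\pi^2$, and let $0=\nu_0<\nu_1<\cdots$ be the distinct eigenvalues. Comparing~\eqref{e:weyl} on $\M$ and on the standard sphere, we find $\nu_j\sim j/2$. Thus~\eqref{e:MD} holds with $\Lambda$ the spectrum and with $\delta(\Lambda)=2$. By Theorem~\ref{t:main}, $\M$ is a Sasakian space form, and $\theta:=T/4\pi\leq1$ by Lemma~\ref{l:resonance}. We have to identify this space form.

We first show that $\theta=1$. Up to factors $1+o(1)$, we know the following. There are $\pi^2\lambda^2/2$ eigenvalues below $\lambda$, and level $\ell$ provides $4\lambda^2/\ell^2$ of them. These fill an arithmetic progression $\Gamma_\ell$ of step $\ell/2\theta$, with $\Gamma_1=\frac{1}{2\theta}\IZ$. Finally, since $\sigma(2j+1)\geq2j+1$, each $\nu_j$ has multiplicity at least $4\nu_j$.

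The $\nu_j$ that are not in $\Gamma_1$ have density $2-2\theta$. They thus carry at least $4(1-\theta)\lambda^2$ eigenvalues below $\lambda$, and so
$$1-\theta\leq\frac{\pi^2}{8}-1<0.24.$$
Suppose that some $\Gamma_\ell$ is not contained in $\Gamma_1$, and take $\ell\geq3$ minimal with this property. Then $\Gamma_\ell$ is disjoint from $\Gamma_1$, hence from all the lower levels. It carries at least $4\theta\lambda^2/\ell$ eigenvalues below $\lambda$, so that
$$\theta\leq\ell\sum_{\ell'\geq\ell,\ \ell'\text{ odd}}\frac{1}{\ell'^2}<0.71.$$
Indeed, this quantity equals $3(\pi^2/8-1)$ for $\ell=3$, and it is at most $\frac1\ell+\frac12$ in general. This is a contradiction. Hence all the levels lie in $\Gamma_1$, only $o(\lambda^2)$ eigenvalues are outside $\Gamma_1$, and $\theta=1$.

We now show that $\kappa=1$. All the large elements of $\frac12\IZ$ are eigenvalues, so that $\nu_j-j/2$ is eventually nonincreasing. By~\eqref{e:heat}, modulo $\cO(t^\infty)$,
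$$\sum_j\sigma(2j+1)e^{-t\nu_j}=\frac{\pi^2}{t^2}e^{\kappa t/4},\qquad\sum_j\sigma(2j+1)e^{-tj/2}=\frac{\pi^2}{t^2}e^{t/4}.$$
The terms of order $t^{-1}$ show that $\nu_j-j/2$ converges to $c:=(1-\kappa)/4$. The gaps then tend to $1/2$. Hence the large $\nu_j$ are exactly the large elements of $\frac12\IZ$, and $\nu_j=j/2+c$ for large $j$. The sum
$$\sum_j\sigma(2j+1)\big(e^{-t\nu_j}-e^{-t(j/2+c)}\big)$$
is therefore finite. It is $\cO(t^\infty)$, so it vanishes identically. Letting $t\to\infty$, we get $c=\nu_0=0$, i.e. $\kappa=1$. Thus $\M$ is a quotient of the standard sphere with the same volume, and the proof is complete.

\appendix

\section{The case of metrics invariant under a torus}\label{a:toric}

In this appendix, we complete the proof of items (3) and (4) of Lemma~\ref{l:residues}.

\subsection{The examples}

Let $a=(a_1,a_2)$ be a smooth closed curve, star-shaped with respect to the origin of $\IR^2$, and parametrized by $x$ so that $a_1a_2'-a_2a_1'=1$. Then $a''+qa=0$ for some periodic function $q$, whose jet at a given point can be prescribed arbitrarily. Let $m>0$ and $W$ be periodic functions of $x$. On the $3$-torus with coordinates $(x,\theta_1,\theta_2)$, set
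$$\alpha=a\cdot d\theta,\qquad\eta=m^{-1/2}dx-im^{1/2}a'\cdot d\theta.$$
Then $d\mu=dx\,d\theta$ and $\omega=(\sqrt m)'\eta^2+\frac12qm\,\alpha$, so that
$$\kappa=\tfrac12(qm-m''),\qquad\tau=-qm,\qquad i\nabla_0\tau=\tau^2,\qquad J=q^3m^3,$$
$$X=\sqrt m\,(m''-qm)',\qquad Y=\sqrt m\,(q'm+2qm'),\qquad Z=\sqrt m\,W'.$$
On the Fourier mode $e^{ip\cdot\theta}$, the operator $P$ becomes
\begin{equation}\label{e:ode}
-\partial_xm\partial_x+\frac{\rho^2y^2}{m}+W,\qquad\rho y:=p_1a_2-p_2a_1.
\end{equation}
Here $\rho>0$ and $x_0$ are determined by $y(x_0)=0$ and $y'(x_0)=1$. One has $y''+qy=0$ and $dp=\rho\,d\rho\,dx_0$.

For large $p$, the restriction of $\Pi$ to this mode is localized at $x_0$. Its trace tends to $1$, so that it has rank one. The operator $L$ acts on its range by a scalar $E$, which is the $k$-th level of~\eqref{e:ode} in the well $x_0$. It has an expansion~\cite{HS84}
$$E\sim\ell\rho+E_0(x_0)+E_1(x_0)\rho^{-1}+E_2(x_0)\rho^{-2}+\cdots.$$
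We compute residues using (H4). Replacing the sum over $p\in\IZ^2$ by an integral does not change the poles. Hence the residue of an invariant Toeplitz operator is the integral against $\mu$ of the coefficient of $\rho^{-2}$ in its eigenvalue. Applying this to $E$ and to $\dot E/E$, we get
\begin{equation}\label{e:toricres}
\res(\Pi P)=\int E_2\,d\mu,\qquad\res(\Pi\dot PP^{-1})=\frac{d}{ds}\int\Big(\frac{E_1}{\ell}-\frac{E_0^2}{2\ell^2}\Big)d\mu,
\end{equation}
where, in the second formula, only $m$ depends on $s$.

\subsection{The quantization rule}

In this paragraph, we work with formal Laurent series at $x_0$, and we set $[f]_n:=\Res_{x_0}(fy^{-n}dx)$. We view it as a function of $x_0$, and we write $\equiv$ for equality modulo total derivatives. The Taylor expansion of $y$ gives $[f]_1=f$ and
\begin{gather*}
2[f]_3=f''+qf,\qquad24[f]_5=f''''+10(qf')'+(3q''+9q^2)f,\\
720[1]_7=5q''''+130q'^2+155qq''+225q^3.
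\end{gather*}
As $y$ is antisymmetric in $(x,x_0)$, one has $[f]_n\equiv f[1]_n$ for odd $n$.

Let $du=dx/m$ and $\mathcal{V}:=\rho^2y^2-m(E-W)$. The eigenvalue equation reads $\partial_u^2\Psi=\mathcal{V}\Psi$. It has a WKB solution whose leading amplitude vanishes to order $k$ at $x_0$~\cite{HS84}. Thus $\Phi:=-\partial_u\Psi/\Psi$ solves $\Phi^2-\partial_u\Phi=\mathcal{V}$, and $\Res(\Phi\,du)=-k$. As usual, $\Phi=\Phi_*+\partial_u\Phi_*/(2\Phi_*)$, where $\Phi_*$ is the part of $\Phi$ that is odd in $\mathcal{V}^{1/2}$. Hence
$$\ell=-2\Res(\Phi_*\,du).$$
Solving the Riccati equation, one finds, modulo derivatives in $u$,
$$\Phi_*=\mathcal{V}^{1/2}+\frac{\partial_u^2\mathcal{V}}{48\,\mathcal{V}^{3/2}}-\frac{(\partial_u^2y^{-1/2})^2}{8\rho^3y^2}+\cO(\rho^{-4}).$$
The third term does not depend on $E-W$ at this order. It is most easily obtained by the Liouville substitution $d\tilde u=y\,du$, $\tilde\Psi=y^{1/2}\Psi$.

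Take first $W=0$ and write $E=\rho e$. Expanding in powers of $\rho^{-1}$, we get
\begin{equation}\label{e:BS}
\ell=e+F_1(e)\rho^{-1}+F_2(e)\rho^{-2}+F_3(e)\rho^{-3}+\cO(\rho^{-4}),
\end{equation}
$$F_1=A_1e^2+B_1,\qquad F_2=A_2e^3+B_2e,\qquad F_3=A_3e^4+B_3e^2+C_3.$$
The first term of $\Phi_*$ gives
$$A_1=\tfrac14[m]_3=\tfrac18(m''+qm),\qquad A_2=\tfrac18[m^2]_5,\qquad A_3=\tfrac{5}{64}[m^3]_7.$$
For the second one, integrations by parts show that
$$\Res\frac{(2myy')'m^jdx}{y^{2j+3}}=\frac{1}{j+1}\Big[\frac{3(m^{j+1})''}{2j+1}-(2j+3)qm^{j+1}\Big]_{2j+1},$$
and this leads to
\begin{gather*}
B_1=\tfrac18(qm-m''),\qquad B_2=\tfrac{1}{96}\big[15qm^2-(m^2)''\big]_3,\\
B_3=\tfrac{1}{192}\big[(m^3)''+35qm^3-12mm'^2\big]_5.
\end{gather*}
The third one gives
$$C_3=\tfrac1{64}\Res\big(m(3my'^2-2m'yy'+2qmy^2)^2y^{-7}dx\big).$$
It is evaluated thanks to $\Res(fy'^jy^{-j-3}dx)=[\mathsf{T}_jf]_3$, where $\mathsf{T}_0f=f$ and
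\begin{equation}\label{e:recursion}
(j+2)\mathsf{T}_jf=\mathsf{T}_{j-1}(f')-(j-1)\mathsf{T}_{j-2}(qf).
\end{equation}
Altogether,
\begin{align*}
1536A_3&\equiv\tfrac16m^3(5q''''+130q'^2+155qq''+225q^3),\\
1536B_3&\equiv m^3(q''''+6q'^2+41qq''+105q^3)-12mm'^2(q''+3q^2),\\
1536C_3&\equiv m^3\big(-\tfrac12q''''-\tfrac{11}{3}q'^2+\tfrac{23}{6}qq''+\tfrac{51}{2}q^3\big)+4mm'^2(q''-3q^2).
\end{align*}
Finally, inverting~\eqref{e:BS}, we obtain
\begin{equation}\label{e:inversion}
E_0=-F_1,\qquad E_1=-F_2+F_1\partial_eF_1,\qquad E_2=-F_3+\partial_e(F_1F_2)-\tfrac16\partial_e^2(F_1^3),
\end{equation}
where the right-hand sides are evaluated at $e=\ell$.

\subsection{Proof of item (3)}

By~\eqref{e:inversion},
$$\frac{E_1}{\ell}-\frac{E_0^2}{2\ell^2}=\ell^2\Big(\frac32A_1^2-A_2\Big)+(A_1B_1-B_2)-\frac{B_1^2}{2\ell^2}.$$
One has $B_1=\kappa/4$, $A_1+B_1=-\tau/4$ and $\frac13A_2+B_2\equiv\frac{3}{32}\tau^2$. The coefficient of $\ell^{-2}$ is thus $-\kappa^2/32$, and
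$$\frac13\Big(\frac32A_1^2-A_2\Big)+A_1B_1-B_2\equiv\frac{\tau^2-\kappa^2}{32}-\frac{3\tau^2}{32}=-\frac{\kappa^2+2\tau^2}{32}.$$
By~\eqref{e:toricres}, this proves item (3) on our examples.

On these examples, $\varepsilon=-\dot m/2m$ is an arbitrary real function of $x$. The four quantities~\eqref{e:list4} are real, and they are linearly independent as functions of the jet of $(m,q)$. Indeed, at $(m,q)=(1,0)$, the first two have the independent linearizations $\kappa''$ and $\tau''$, while the last two are $\kappa\tau$ and $\tau^2$. The examples therefore determine the four universal coefficients, and item (3) holds in general.

\subsection{Proof of item (4)}

The difference between $E_2$ and the universal expression is a polynomial in the jet of $(m,q,W)$, homogeneous of degree $3$ in $(m,W)$. Its integral vanishes for all periodic $m>0$ and $W$. Its variational derivatives with respect to $m$ and $W$ thus vanish at every jet. By Euler's identity, it is a total derivative. Hence we can identify the coefficients by computing modulo total derivatives.

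Take first $W=0$. By~\eqref{e:inversion}, $E_2=\ell^4e_4+\ell^2e_2+e_0$, with
\begin{align*}
e_4&=-A_3+5A_1A_2-5A_1^3,\\
e_2&=-B_3+3A_1B_2+3B_1A_2-6A_1^2B_1,\\
e_0&=-C_3+B_1B_2-A_1B_1^2.
\end{align*}
We sort the terms by their degree in $q$. In degrees $0$, $2$ and $3$, the monomials heading the next table form a basis modulo total derivatives. For instance,
$$m^3qq''\equiv-m^3q'^2+\tfrac32q^2m^2m''+3q^2mm'^2.$$
In degree $1$, each class has a unique representative in which $q$ is not differentiated, and we only record its coefficient on $qm^2m''''$. All the rows above the last horizontal line have been multiplied by $1536$.
$$\renewcommand{\arraystretch}{1.25}
\begin{array}{c|ccccccc}
&mm'''^2&m''^3&qm^2m''''&m^3q'^2&q^2m^2m''&q^2mm'^2&q^3m^3\\\hline
A_3&0&0&\frac52&-\frac{25}{6}&\frac{155}{4}&\frac{155}{2}&\frac{75}{2}\\
B_3&0&0&3&-35&\frac{123}{2}&87&105\\
C_3&0&0&-\frac32&-\frac{15}{2}&\frac{23}{4}&-\frac12&\frac{51}{2}\\
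A_1A_2&-2&3&5&-3&\frac{47}{2}&9&9\\
B_1A_2&2&-3&-1&-3&\frac{11}{2}&9&9\\
A_1B_2&2&-3&13&-15&\frac{71}{2}&13&15\\
B_1B_2&-2&3&-17&-15&\frac{11}{2}&13&15\\
A_1^3&0&3&0&0&9&0&3\\
A_1^2B_1&0&-3&0&0&3&0&3\\
A_1B_1^2&0&3&0&0&-3&0&3\\\hline
e_4&-10&0&\frac{45}{2}&-\frac{65}{6}&\frac{135}{4}&-\frac{65}{2}&-\frac{15}{2}\\
e_2&12&0&33&-19&\frac{87}{2}&-21&-51\\
e_0&-2&0&-\frac{31}{2}&-\frac{15}{2}&\frac{11}{4}&\frac{27}{2}&-\frac{27}{2}\\\hline
|X|^2&1&0&2&1&-1&-1&0\\
X\cdot Y&0&0&-1&-1&\frac32&1&0\\
|Y|^2&0&0&0&1&-2&0&0\\
2\kappa|\tau|^2&0&0&0&0&-1&0&1\\
J&0&0&0&0&0&0&1
\end{array}$$
The invariant $\kappa^3$ is the only one with a component on $m''^3$, so its coefficient vanishes. Columns $1$, $3$, $4$, $5$ and $7$ form a triangular system, whose solution is given by the first five columns of the table in Lemma~\ref{l:residues}.

\begin{remark}
Column $6$ was not used, and it provides a check for each of the three rows. The last column gives $-(5\ell^4+34\ell^2+9)/1024$, which is the classical coefficient for Mathieu's equation ($m=q=1$).
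\end{remark}

We now turn to the terms involving $W$. Adding a constant $c$ to $W$ adds $c\res\Pi$ to $\res(\Pi P)$, and $\res\Pi$ is invariant under deformations of $(m,W)$. No nontrivial combination of $\int W^2$, $\int\kappa W$, $\int\kappa^2$ and $\int\tau^2$ has this property. Hence the last four quantities in~\eqref{e:list6} do not appear.

The three remaining coefficients can be read on the part of $E_2$ that is quadratic in $(m-1,q,W)$. When $m=1$ and $q=0$, completing the square in~\eqref{e:ode} gives $E_2\equiv-W'^2/4$. This is the column $|Z|^2$. To first order in $W$, the quantization rule shows that $E$ is shifted by a quantity $\delta E$ such that
$$\Big(1+\frac{\partial_eF_1}{\rho}+\frac{\partial_eF_2}{\rho^2}\Big)\delta E=W+\frac{e[mW]_3}{2\rho}+\frac{1}{\rho^2}\Big(\frac{3e^2}{8}[m^2W]_5+[\mathcal{B}W]_3\Big)+\cO(\rho^{-3}).$$
Here $\mathcal{B}$ is the differential operator obtained by applying~\eqref{e:recursion} to the second term of $\Phi_*$. It satisfies $[\mathcal{B}1]_3=B_2$, and $\mathcal{B}W=W''/32$ when $m=1$ and $q=0$. As $e=\ell-F_1/\rho+\cdots$, the coefficient of $\rho^{-2}$ in $\delta E$ is
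\begin{multline*}
-\tfrac12(3A_1\ell^2+B_1)\big([mW]_3-W[m]_3\big)\\
+\tfrac38\ell^2\big([m^2W]_5-W[m^2]_5\big)+\big([\mathcal{B}W]_3-WB_2\big).
\end{multline*}
Modulo total derivatives and cubic terms, these three summands are
$$-\tfrac14(3A_1\ell^2+B_1)W'',\qquad-\tfrac1{32}\ell^2Wm'''',\qquad\tfrac{1}{96}W(m''''-6q'').$$
To first order, $X=m'''-q'$ and $Y=q'$. The sum is therefore equivalent to
$$\frac{\ell^2}{32}Z(4X+7Y)-\frac{1}{96}Z(4X-5Y).$$
This gives the columns $Z\cdot X$ and $Z\cdot Y$, and it ends the proof of Lemma~\ref{l:residues}.

\section{Heisenberg pseudodifferential calculus}\label{a:pdo}

We gather here the standard properties of the Heisenberg calculus~\cite{BG88,Pon08} that were used above. We refer to~\cite{BdMG81,EM98,Pon08b} for the ideal of Hermite operators and for generalized Szeg\H{o} projectors.

Let $(\rho,\zeta_1,\zeta_2)$ be the symbols of $(D,-iX_1,-iX_2)$. For $j\in\frac12\IZ$, we denote by $\cI^j$ the space of Heisenberg operators whose local symbols are rapidly decaying for $\rho\leq0$ and have an expansion
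$$\sum_{r\in j-\frac12\IZ_+}\rho^{r}a_r(x,\zeta/\sqrt\rho),\qquad\rho\to+\infty,$$
where $a_r(x,\cdot)$ is a Schwartz function of parity $(-1)^{2r}$. They have Heisenberg order $2j$. The parity condition says that the terms are homogeneous under $(\rho,\zeta)\mapsto(t^2\rho,t\zeta)$ for all real $t\neq0$. This is preserved by the formulas for products, adjoints and changes of charts.

\smallskip
\noindent\textbf{(H1)} The spaces $\cI^j$ form a filtered $*$-algebra. It is invariant under contact diffeomorphisms and under multiplication by differential operators or by a parametrix of $P$. Its elements have smooth kernels away from the diagonal, and those of $\cI^0$ are bounded on $L^2$. The principal symbol is the Weyl quantization of $a_j(x,\cdot)$, acting on $L^2(\IR)$. It is multiplicative. The principal symbol of $D$ is the identity, and that of $P$ is the harmonic oscillator $H$, with simple eigenvalues $\ell=2k+1$ and eigenprojectors $\pi_k$.

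\smallskip
\noindent\textbf{(H2)} There is a selfadjoint $\Pi\in\cI^0$ with principal symbol $\pi_k$ such that $\Pi^2-\Pi$ and $[P,\Pi]$ are smoothing. Its symbol is built term by term. At each order, the first condition determines the two diagonal blocks with respect to $\pi_k$. The second one determines the off-diagonal blocks, because $H-\ell$ is invertible on $\ker\pi_k$. The full symbol is thus unique, local and smooth in parameters. A smoothing correction turns $\Pi$ into an orthogonal projector, and we set $\cT^j:=\Pi\cI^j\Pi$. The principal symbol of an element of $\cT^j$ is a scalar multiple of $\pi_k$, and this scalar is the symbol of \S\ref{ss:landau}. As the Weyl symbol of $\pi_k$ is even, only integer orders occur.

\smallskip
\noindent\textbf{(H3)} If $K_t$ is a smooth family of skew-adjoint elements of $\cI^0$, then the solution to $\dot{\mathcal{U}}_t=K_t\mathcal{U}_t$, $\mathcal{U}_0=\operatorname{Id}$, is a smooth family in $\operatorname{Id}+\cI^0$. One solves the equation on symbols and then applies Duhamel's formula.

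\smallskip
\noindent\textbf{(H4)} The noncommutative residue~\cite{Pon07} is a trace on Heisenberg operators of integer order. It is the integral of a density, which is computed from the part of the symbol of Heisenberg degree $-4$ and which is $\mathcal{C}^\infty(\M)$-linear. Up to a universal factor, $\res A$ is the residue at $s=0$ of $\tr(A(P+C)^{-s})$, for $C$ large. We normalize it as in \S\ref{ss:landau}. This does not depend on $k$, since $\pi_k$ has rank one.

\smallskip
\noindent\textbf{(H5)} Consider a product of the operators $\Pi$, $P^{\pm1}$, $D$, $\dot P$ and $(\Pi D\Pi)^{-1}$. By (H2), each term of its symbol at a point is a universal polynomial in the jets of the data, written in normal coordinates and in a synchronous frame for the Tanaka--Webster connection. As for the heat coefficients in~\cite{BGS84}, the residue density is then a universal polynomial of spin $0$ in the covariant derivatives of $\kappa$, $\tau$, $\overline\tau$ and $W$ (and of $\varepsilon$ and $\overline\varepsilon$). Its weight is given by rescaling $g$. Finally, reversing the orientation of $\xi$ exchanges $\nabla_+$ with $\nabla_-$, $\tau$ with $\overline\tau$, $\varepsilon$ with $\overline\varepsilon$ and $i\nabla_0$ with $-i\nabla_0$, and it replaces our operator by its complex conjugate. Hence the polynomial can be chosen with real coefficients.

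\begin{thebibliography}{BdMG81}

\bibitem[AR23]{AR23} V.~Arnaiz and G.~Rivi\`ere, \emph{Quantum limits of perturbed sub-Riemannian contact Laplacians in dimension 3}, arXiv:2306.10757.

\bibitem[BG88]{BG88} R.~Beals and P.~Greiner, \emph{Calculus on Heisenberg manifolds}, Ann. of Math. Stud. 119, Princeton Univ. Press, 1988.

\bibitem[BGS84]{BGS84} R.~Beals, P.~Greiner and N.~Stanton, \emph{The heat equation on a CR manifold}, J. Differential Geom. \textbf{20} (1984), 343--387.

\bibitem[Ben25]{Ben25} L.~Benedetto, \emph{Quantum ergodicity for contact metric structures}, arXiv:2507.18216.

\bibitem[BdM06]{BdM06} L.~Boutet de Monvel, \emph{Vanishing of the logarithmic trace of generalized Szeg\"o projectors}, arXiv:math/0604166.

\bibitem[BdMG81]{BdMG81} L.~Boutet de Monvel and V.~Guillemin, \emph{The spectral theory of Toeplitz operators}, Ann. of Math. Stud. 99, Princeton Univ. Press, 1981.

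\bibitem[CdV24]{CdV24} Y.~Colin de Verdi\`ere, \emph{Classical and quantum mechanics on 3D contact manifolds}, arXiv:2409.12665.

\bibitem[CHT18]{CHT18} Y.~Colin de Verdi\`ere, L.~Hillairet and E.~Tr\'elat, \emph{Spectral asymptotics for sub-Riemannian Laplacians, I}, Duke Math. J. \textbf{167} (2018), 109--174.

\bibitem[Eng92]{Eng92} M.~Engman, \emph{New spectral characterization theorems for $S^2$}, Pacific J. Math. \textbf{154} (1992), 215--229.

\bibitem[EM98]{EM98} C.~Epstein and R.~Melrose, \emph{Contact degree and the index of Fourier integral operators}, Math. Res. Lett. \textbf{5} (1998), 363--381.

\bibitem[Gui78]{Gui78} V.~Guillemin, \emph{Some spectral results for the Laplace operator with potential on the $n$-sphere}, Adv. Math. \textbf{27} (1978), 273--286.

\bibitem[HS84]{HS84} B.~Helffer and J.~Sj\"ostrand, \emph{Multiple wells in the semi-classical limit I}, Comm. Partial Differential Equations \textbf{9} (1984), 337--408.

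\bibitem[Hel77]{Hel77} J.~W.~Helton, \emph{An operator algebra approach to partial differential equations; propagation of singularities and spectral theory}, Indiana Univ. Math. J. \textbf{26} (1977), 997--1018.

\bibitem[HPT18]{HPT18} E.~Humbert, Y.~Privat and E.~Tr\'elat, \emph{Geometric and spectral characterization of Zoll manifolds, invariant measures and quantum limits}, arXiv:1811.12717.

\bibitem[Kaw79]{Kaw79} T.~Kawasaki, \emph{The Riemann--Roch theorem for complex $V$-manifolds}, Osaka J. Math. \textbf{16} (1979), 151--159.

\bibitem[MR16]{MR16} F.~Maci\`a and G.~Rivi\`ere, \emph{Concentration and non-concentration for the Schr\"odinger evolution on Zoll manifolds}, Comm. Math. Phys. \textbf{345} (2016), 1019--1054.

\bibitem[Pon07]{Pon07} R.~Ponge, \emph{Noncommutative residue for Heisenberg manifolds. Applications in CR and contact geometry}, J. Funct. Anal. \textbf{252} (2007), 399--463.

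\bibitem[Pon08a]{Pon08} R.~Ponge, \emph{Heisenberg calculus and spectral theory of hypoelliptic operators on Heisenberg manifolds}, Mem. Amer. Math. Soc. \textbf{194} (2008), no.~906.

\bibitem[Pon08b]{Pon08b} R.~Ponge, \emph{Noncommutative residue invariants for CR and contact manifolds}, J. Reine Angew. Math. \textbf{614} (2008), 117--151.

\bibitem[Riv23]{Riv23} G.~Rivi\`ere, \emph{Asymptotic regularity of sub-Riemannian eigenfunctions in dimension 3: the periodic case}, arXiv:2311.02990.

\bibitem[Sco83]{Sco83} P.~Scott, \emph{The geometries of $3$-manifolds}, Bull. London Math. Soc. \textbf{15} (1983), 401--487.

\bibitem[Teu91]{Teu91} E.~Teufel, \emph{A generalization of the isoperimetric inequality in the hyperbolic plane}, Arch. Math. \textbf{57} (1991), 508--513.

\bibitem[Wad75]{Wad75} A.~W.~Wadsley, \emph{Geodesic foliations by circles}, J. Differential Geom. \textbf{10} (1975), 541--549.

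\bibitem[Wei77]{Wei77} A.~Weinstein, \emph{Asymptotics of eigenvalue clusters for the Laplacian plus a potential}, Duke Math. J. \textbf{44} (1977), 883--892.

\bibitem[Yau93]{Yau93} S.-T.~Yau, \emph{Open problems in geometry}, Proc. Sympos. Pure Math. \textbf{54}, Part 1, Amer. Math. Soc., 1993, 1--28.

\bibitem[Zel96]{Zel96} S.~Zelditch, \emph{Maximally degenerate Laplacians}, Ann. Inst. Fourier \textbf{46} (1996), 547--587.

\bibitem[Zel14]{Zel14} S.~Zelditch, \emph{Gaussian beams on Zoll manifolds and maximally degenerate Laplacians}, arXiv:1404.2906.

\end{thebibliography}

\end{document}
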